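# Max-Cut Estimation via Overlapping Cells: Sublinear Algorithms Cannot Match Goemans–Williamson

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how well the maximum cut of a graph can be estimated from a small part of its adjacency lists. We prove that a $0.876$-approximation requires $n^{1-o(1)}$ queries, even on graphs of bounded degree. Hence no truly sublinear algorithm attains the Goemans–Williamson ratio $0.878\ldots$; such a bound was previously known only above $16/17$. On locally tree-like graphs of degree $d$, we show that the best additive error achievable with $n^{1-\Omega(1)}$ queries is $(\frac12+o_d(1))\,d^{-1/4}$. It is attained by exploring small cells around random centers.

## 1 Introduction

A large network can often be inspected only locally, one neighborhood at a time. Some of its global parameters can still be estimated this way, and the size of the maximum cut is a standard test case. Half of the edges can always be cut, and semidefinite programming gives the ratio $\alpha_{GW}=0.878\ldots$ in polynomial time [11]. Can an algorithm that reads only $n^{1-\Omega(1)}$ of the $n$ adjacency lists do as well? We show that it cannot, whatever its running time.

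**The problem.** Let $G=(V,E)$ be a simple graph with $n$ vertices and maximum degree at most $d$, where $d$ is a constant. The algorithm knows $V$, and $\mathrm{Query}(v)$ returns the neighbors of $v$. Let $\mathrm{mc}(G)$ be the size of a maximum cut divided by $dn/2$.

An *$\alpha$-approximation* outputs a number in $[\alpha\,\mathrm{mc}(G),\mathrm{mc}(G)]$ with probability at least $2/3$. An *estimate with error $\eta$* outputs a number in $[\mathrm{mc}(G)-\eta,\mathrm{mc}(G)]$ with probability at least $2/3$. The cost of an algorithm is its number of queries. We write $\log$ for the logarithm in base 2, and assume throughout that $n$ is large.

**Related work.** Goldreich and Ron [13] test bipartiteness with $\tilde O(\sqrt n)$ queries. Bogdanov, Obata and Trevisan [3] showed in 2002 that every ratio above $16/17\approx0.941$ requires $\Omega(n)$ queries. To our knowledge, this has remained the only range of ratios with a near-linear lower bound. For the ratio $1/2+\varepsilon$, the known bound is $n^{1/2+\Omega(\varepsilon/\log(1/\varepsilon))}$ [6, 24].

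On the algorithmic side, Peng and Yoshida [20] beat $1/2$ on expanders, and Yoshida [25] studies tolerant testers for bipartiteness and unique games. Fei and Rubinfeld [9] connect random-walk testers with semidefinite programming, and ask whether this connection gives sublinear tolerant testers for general graphs. These works leave open whether the full guarantee of the semidefinite program is available in sublinear time.

Our algorithm in Section 2 resembles that of Mathieu and Zhou [18] for reconstructing a graph from distance queries, which builds on the centers of Thorup and Zwick [23]. Theirs selects random centers, covers the graph by slightly overlapping cells, searches each cell exhaustively, and replaces expensive counts by sampled estimates. Ours borrows the random centers and sampled estimates.

**Our results.** In Section 2, we give an algorithm for locally tree-like graphs. It explores a ball of radius $t$ around each center and around each sampled vertex, and reads a cut off the overlaps of these balls. It makes $n^{1-\Omega(1)}$ queries and has error $(\frac12+o_d(1))d^{-1/4}$.

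The fourth root has a simple explanation. With $b=d-1$, a cell has about $b^t$ vertices, so we can afford just under $n/b^t$ centers. The cell of a vertex then overlaps the cells of about $b^t$ centers, at distance $2t$. If a hidden cut has correlation $\theta$ across an edge, each of these centers has correlation $\theta^{2t}$ with the vertex. The signal-to-noise ratio is therefore $(b\theta^4)^t$.

In Section 3, we show that no strategy detects the hidden cut when $b\theta^4<1$. Whatever an adaptive algorithm explores is again a family of slightly overlapping cells, and we bound the information carried by the overlaps. The result holds for planted constraints of any arity.

In Section 4, we deduce two lower bounds of $n^{1-o(1)}$ queries. The first is our main result: it holds for every $0.876$-approximation. In particular, even the value of the Goemans–Williamson relaxation cannot be approximated within a factor $0.998$ with $n^{1-\Omega(1)}$ queries. The second matches the error of Section 2, including the leading constant. It also shows that values $\frac12+\varepsilon$ and $\frac12+5\varepsilon^2$ cannot be told apart, whereas polynomial time suffices to separate $\frac12+\varepsilon$ from $\frac12+\Omega(\varepsilon/\log(1/\varepsilon))$ [5].

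We do not determine the best ratio on general graphs. It also remains open whether our bound $n^{1-o(1)}$ can be raised to $\Omega(n)$.

**Other models.** For polynomial time, $\alpha_{GW}$ is optimal under the Unique Games Conjecture [17], and a recent preprint proves NP-hardness directly [19]. Our bound is unconditional and lies below that threshold.

In dense graphs, a constant number of adjacency-matrix queries gives any constant additive error [12]. In the streaming model, beating $1/2$ requires linear space in one pass [16], and $\Omega(\sqrt n/p)$ space in $p$ passes [8].

## 2 Locally Tree-Like Graphs

We call an $n$-vertex graph *$c$-tree-like* if at most $\sqrt n$ of its vertices lie on cycles of length at most $c\log n$.

**Theorem 1.** *Fix $d\ge3$ and $c,\varepsilon>0$, and let $b=d-1$. There are $\beta>0$ and a randomized algorithm with query complexity $O(n^{1-\beta})$ which, on every $c$-tree-like graph of maximum degree at most $d$, estimates $\mathrm{mc}(G)$ with error*
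$$\frac{b^{3/4}+b^{1/4}}{2d}+4\varepsilon .$$

The algorithm has two phases. In the first, it chooses centers and explores their cells. Each assignment of weights to the centers then defines a fractional cut, whose value at a vertex can be computed from the overlaps of cells. In the second phase, it estimates the values of all these cuts from one sample of vertices.

Let $A$ be the adjacency matrix multiplied by $-1/d$. For $x\in[-1,1]^V$, let
$$\mathrm{val}(x)=\frac1n\sum_{u\in V}\frac1d\sum_{v\sim u}\frac{1-x_ux_v}{2}=\frac{|E|}{dn}+\frac{\langle x,Ax\rangle}{2n}.$$
This function is multilinear, so its maximum over the cube is $\mathrm{mc}(G)$.

Put $\lambda_0=(b^{3/4}+b^{1/4})/d<1$, $\lambda=\lambda_0+2\varepsilon$ and $\rho=2\sqrt b/d$. We may assume $\lambda\le1$. Define $\kappa>1$ by $\rho(\kappa+1/\kappa)/2=\lambda_0+\varepsilon$. Then $\kappa^4>b$.

Let $t=\lfloor c'\log n\rfloor$, where $c'>0$ is small enough that $4t+1\le c\log n$ and $(2d\kappa)^{4t}\le\sqrt n$. Let $p=\kappa^{-4t}\log n$, and fix an integer $R$ with $(1-\varepsilon/2)^R\le\varepsilon/20$.

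The *cell* of a vertex is the ball of radius $t$ around it. With $P_t$ the Chebyshev polynomial of the first kind of degree $t$, let
$$K=P_t(A/\rho)^2,\qquad T=I+\tfrac12(A-\lambda I).$$
The entry $K(u,a)$ is the inner product of $P_t(A/\rho)\mathbf 1_u$ and $P_t(A/\rho)\mathbf 1_a$. It can therefore be computed from the cells of $u$ and $a$.

Given sets of centers $C_0,\dots,C_{R-1}$, an *advice* is a tuple $\alpha=(\alpha_0,\dots,\alpha_{R-1})$ of vectors. Here $\alpha_j$ is supported on $C_j$, and its entries are multiples of $1/n$ in $[-n,n]$. An advice defines
$$x_0=0,\qquad x_{j+1}=\mathrm{clip}(Tx_j+K\alpha_j),\qquad x^\alpha=x_R,$$
where $\mathrm{clip}$ projects each coordinate onto $[-1,1]$.

> **Cell-Estimate**$(V)$
> 1. For $0\le j<R$, put each vertex in $C_j$ independently with probability $p$.
> 2. If $\sum_j|C_j|>2Rpn$, return $0$.
> 3. Query every vertex in the cell of every center.
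> 4. Let $X$ be a multiset of $\lceil4\varepsilon^{-2}Rpn\ln n\rceil$ uniformly random vertices.
> 5. Query every vertex within distance $t+R$ of $X$.
> 6. For every advice $\alpha$, compute $\widehat{\mathrm{val}}(\alpha)=\frac1{|X|}\sum_{u\in X}\frac1d\sum_{v\sim u}\frac{1-x^\alpha_ux^\alpha_v}{2}$.
> 7. Return $\max_\alpha\widehat{\mathrm{val}}(\alpha)-\varepsilon$.

Theorem 1 follows from Lemmas 2 and 3.

**Lemma 2.** *The algorithm makes $n^{1-\Omega(1)}$ queries. With probability $1-o(1)$, it does not stop in line 2, and $|\widehat{\mathrm{val}}(\alpha)-\mathrm{val}(x^\alpha)|\le\varepsilon$ for every advice $\alpha$.*

*Proof.* The value $x^\alpha_v$ depends only on $\alpha$ and on the entries $K(w,a)$ with $a$ a center and $w$ within distance $R-1$ of $v$, together with the edges near $v$. So line 6 needs no further queries. The number of queries is
$$O(b^t\,pn\log n)=O\big(n\,(b/\kappa^4)^t\log^2n\big)=n^{1-\Omega(1)}.$$

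Since $pn\ge\sqrt n$, a Chernoff bound handles line 2. There are then at most $(2n^2+1)^{2Rpn}\le n^{6Rpn}$ advices. By Hoeffding's inequality, each estimate fails with probability at most $2n^{-8Rpn}$. A union bound completes the proof. ∎

**Lemma 3.** *With probability at least $9/10$, some advice satisfies $\mathrm{val}(x^\alpha)\ge\mathrm{mc}(G)-\lambda_0/2-2\varepsilon$.*

**Remark.** In [18] the cells cover every edge. Here the cells of the centers cover a vanishing fraction of the graph, and only the eigenvectors with large eigenvalues need to be recovered. Enumerating values on a sample comes from [2, 12], enumerating a top eigenspace from [1], and computing inner products from overlapping explorations from [10, 13]. Line 6 takes exponential time; we bound only the queries.

*Proof of Lemma 3.* Deleting all edges on cycles of length at most $c\log n$ changes $\mathrm{mc}(G)$ by $o(1)$. For each advice, it changes $x^\alpha$ on at most $O(\sqrt n\,d^{2t+R})=o(n)$ vertices. So it suffices to treat graphs of girth greater than $4t+1$, provided that we keep a slack of $\varepsilon/4$.

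In such a graph, the ball of radius $2t$ around a vertex $a$ is a tree, and its adjacency matrix has norm at most $2\sqrt b$. Closed walks of length at most $4t$ from $a$ stay in this ball. Since $|P_t|\le1$ on $[-1,1]$,
$$\|K\mathbf 1_a\|^2=\langle\mathbf 1_a,P_t(A/\rho)^4\mathbf 1_a\rangle\le1. \tag{1}$$

Let $\Pi$ be the projection onto the eigenvectors of $A$ with eigenvalue at least $\lambda_0+\varepsilon$. On the range of $\Pi$, the eigenvalues of $K$ are at least $\kappa^{2t}/4$. We also have $\|K\|\le(2d)^{2t}\le n^{1/4}$, $\|T\|\le3/2$ and $\|T(I-\Pi)\|\le1-\varepsilon/2$.

Let $x^*$ maximize $\langle x,(A-\lambda I)x\rangle$ over the cube. Comparing it with a maximum cut gives $\mathrm{val}(x^*)\ge\mathrm{mc}(G)-\lambda/2$. First-order optimality gives $x^*=\mathrm{clip}(Tx^*)$.

We choose the $\alpha_j$ one at a time. Given $x_j$, which is independent of $C_j$, let $h=T\Pi(x^*-x_j)$. Then $\|h\|\le3\sqrt n$, and $h=Kw$ for some $w$ with $\|w\|\le12\kappa^{-2t}\sqrt n$. Let $\alpha_j$ equal $w/p$ on $C_j$ and $0$ elsewhere. Its entries lie in $[-n,n]$, and by (1),
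$$\mathbb E\|K\alpha_j-h\|^2\le\frac1p\sum_aw_a^2\,\|K\mathbf 1_a\|^2\le\frac{144\,n}{\log n}.$$
Rounding the entries to multiples of $1/n$ changes $K\alpha_j$ by $o(\sqrt n)$ in norm.

The map $\mathrm{clip}$ does not increase distances, so
$$\|x_{j+1}-x^*\|\le\|T(I-\Pi)(x_j-x^*)\|+\|K\alpha_j-h\|.$$
Hence $\mathbb E\|x_R-x^*\|\le(\varepsilon/20+o(1))\sqrt n$. With probability at least $9/10$, we have $\|x_R-x^*\|\le0.6\,\varepsilon\sqrt n$, and then $\mathrm{val}(x_R)\ge\mathrm{val}(x^*)-0.6\,\varepsilon$. Since $\lambda/2=\lambda_0/2+\varepsilon$, the lemma follows with the required slack. ∎

## 3 Planted Instances

We now show that the threshold $b\theta^4=1$ limits every algorithm. The notation of this section is independent of Section 2.

### 3.1 Links, Centers and Cells

Fix $d\ge3$ and $k\ge2$, and let $\Delta=\max(d,k)$ and $b=(d-1)(k-1)$. Take $n$ *variables* with $d$ ports each, and $m=dn/k$ *constraints* with $k$ ports each. Both are called *nodes*. Match the $N=dn$ variable ports to the $N$ constraint ports uniformly at random. The matched pairs are *links*, and they form a bipartite multigraph $B$.

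Every link $e$ has a sign $\sigma_e\in\{\pm1\}$. Let $\nu$ be a distribution on $\{\pm1\}^k$ that is invariant under $y\mapsto-y$.

- In the *null model*, the signs are uniform and independent.
- In the *planted model*, we draw a uniform $x\in\{\pm1\}^n$ and an independent $y_c\sim\nu$ for every constraint $c$. A link from variable $v$ to port $i$ of $c$ gets the sign $x_vy_{c,i}$.

A *link query* names a port, and returns the matched port and the sign. For $k=2$, this is essentially the noisy parity problem of [6].

**Theorem 4.** *Let $\theta>0$ satisfy $b\theta^4<1$, and assume $|\mathbb E_\nu[y_iy_j]|\le\theta$ for all $i\ne j$. For any algorithm making at most $Q=\lfloor n/2^{(\log n)^{2/3}}\rfloor$ link queries, the acceptance probabilities in the two models differ by $o(1)$.*

We may assume that the algorithm queries exactly $Q$ distinct links $e_1,\dots,e_Q$. Let $H_s=\{e_1,\dots,e_s\}$ and $H=H_Q$. The *near end* $u_s$ of $e_s$ is the node named by the query, and the other endpoint is its *far end*. A node is *touched* once it has been named or returned.

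**Definition 5.** A *center* is a node that is untouched when the algorithm names it. A queried link is an *overlap* if its far end was already touched, and a *tree link* otherwise. The tree links form a forest with one tree per center. These trees are the *cells*.

Both models are invariant under renaming the variables and renaming the constraints. We may therefore assume that each center is uniformly random among the untouched nodes of its side. Indeed, we can translate between the algorithm's names and the true names by a random bijection, built as the names are needed.

### 3.2 From Cycles to Indistinguishability

A set $F$ of links is *even* if every node has even degree in $F$. Let $n_2(F)$ be the number of constraints of degree exactly 2 in $F$, and write $\sigma^F=\prod_{e\in F}\sigma_e$.

In the planted model, conditioned on $B$, the expectation $c_F$ of $\sigma^F$ is a product over the nodes and depends only on the links of $F$. It is zero unless $F$ is even, and $|c_F|\le\theta^{n_2(F)}$. The graph $B$ has the same law in both models. So, by Fourier inversion, the likelihood ratio of a transcript (planted over null) is
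$$L=\sum_{F\subseteq H}c_F\,\sigma^F .$$

Fix $\gamma>1$ with $\xi:=\gamma\theta b^{1/4}<1$, and let $\Lambda=\log^5n$. Put $\lambda_e=\gamma$ for a tree link and $\lambda_e=\Lambda$ for an overlap. Write $\lambda^F=\prod_{e\in F}\lambda_e$, and define
$$W=\gamma\sum_{\emptyset\ne F\subseteq H,\ F\text{ even}}\theta^{2n_2(F)}\lambda^F .$$

The next two propositions are proved in Sections 3.3 and 3.4. From now on, all probabilities in this section refer to the null model.

**Proposition 6.** *With probability $1-o(1)$, we have $(L-1)^2\le4W$.*

**Proposition 7.** *With probability $1-o(1)$, we have $W=o(1)$.*

Together they show that $L\to1$ in probability. The total variation distance between the two transcripts is $\mathbb E[\max(1-L,0)]=o(1)$, which proves Theorem 4.

### 3.3 Analysis of the Signs

If $H$ did not depend on the signs, Proposition 6 would follow from orthogonality. We show that adaptivity costs a factor $\Lambda$ per overlap and only $\gamma$ per tree link. A logarithmic loss per variable also appears in the Fourier bounds for decision trees [21, 22], which suggested this argument. Here such a loss on every link would be too large.

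We use the inequality of Burkholder [4] combined with Doob's maximal inequality [7]. For a martingale with $M_0=0$ and $p\ge2$,
$$\Big\|\max_s|M_s|\Big\|_p\le p\,\Big\|\Big(\sum_s(M_s-M_{s-1})^2\Big)^{1/2}\Big\|_p. \tag{2}$$

*Proof of Proposition 6.* Fix $B$ and the algorithm's coins, so that only the signs are random. The link $e_s$ and its type are determined by the earlier signs, and $\sigma_{e_s}$ is uniform given them.

For nonempty even $F$, let $a_F=c_F$ and $\bar a_F=\theta^{n_2(F)}$. For all other $F$, let both be zero. For every set $S$ of links of $B$, define
$$Z_s(S)=\sum_{F\subseteq H_s\setminus S}a_{S\cup F}\,\sigma^F,\qquad W_s(S)=\gamma\sum_{F\subseteq H_s\setminus S}\bar a_{S\cup F}^2\,\lambda^F,$$
$$R(S)=\max_{0\le s\le Q}\frac{|Z_s(S)|}{\sqrt{W_s(S)}} .$$
If $W_s(S)=0$ then $Z_s(S)=0$, and we read the ratio as $0$. Note that $Z_Q(\emptyset)=L-1$ and $W_Q(\emptyset)=W$.

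Let $p=\log^2n$. We prove that $\|R(S)\|_p\le1$ for every $S$, by downward induction on $|S|$. Markov's inequality then gives $R(\emptyset)\le2$ with probability at least $1-2^{-p}$, as required.

Let $R^*$ be the maximum of $1$ and of all $R(S\cup\{e\})$ with $e\notin S$. By induction, $\|R^*\|_p\le(N+1)^{1/p}$. This also covers the base case, in which $S$ contains all links.

A step with $e_s\in S$ changes neither $Z_s(S)$ nor $W_s(S)$. For $e_s\notin S$,
$$Z_s(S)=Z_{s-1}(S)+\sigma_{e_s}Z_{s-1}(S\cup\{e_s\}),$$
$$W_s(S)=W_{s-1}(S)+\lambda_{e_s}W_{s-1}(S\cup\{e_s\}).$$
Write $Z_s(S)=U_s+M_s$. Here $M_s$ is the sum of the increments due to overlaps, which is a martingale. The term $U_s$ collects the initial value and the increments due to tree links.

*The term $U_s$.* Suppose that $e_s\notin S$ is a tree link and $W_{s-1}(S\cup\{e_s\})>0$. Then $S\cup\{e_s\}\cup F$ is even for some $F\subseteq H_{s-1}$. The far end of $e_s$ meets no link of $H_{s-1}$, so it has odd degree in $S$. This forces $W_{s-1}(S)=0$.

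Thus a tree link contributes only at the step where $W_s(S)$ first becomes positive. So $U_s$ has at most one nonzero term: either that increment or the initial value. In both cases,
$$|U_s|\le R^*\sqrt{W_s(S)/\gamma}. \tag{3}$$

*The term $M_s$.* By the recurrences, the squared increments of $M$ up to time $s$ sum to at most $(R^*)^2W_s(S)/\Lambda$. The nonzero values of $W_s(S)$ lie in $[\theta^{2N},\gamma(1+\Lambda)^N]$. This range is covered by at most $N^2$ fixed intervals of the form $(w/2,w]$.

For each such $w$, let $M^w$ keep only the increments of $M$ at times $s$ with $W_s(S)\le w$. The value $W_s(S)$ is known before $\sigma_{e_s}$ is read, so $M^w$ is a martingale. By (2),
$$\Big\|\max_s|M^w_s|\Big\|_p\le p\sqrt{w/\Lambda}\;\|R^*\|_p .$$
Since $W_s(S)$ is nondecreasing, $M_s=M^w_s$ whenever $W_s(S)\in(w/2,w]$. Taking the maximum over $w$ gives
$$\Big\|\max_s\frac{|M_s|}{\sqrt{W_s(S)}}\Big\|_p\le N^{2/p}\,p\sqrt{2/\Lambda}\;\|R^*\|_p. \tag{4}$$

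By (3) and (4),
$$\|R(S)\|_p\le(N+1)^{1/p}\Big(\gamma^{-1/2}+N^{2/p}\,p\sqrt{2/\Lambda}\Big).$$
The right side does not depend on $S$ and tends to $\gamma^{-1/2}<1$. This completes the induction. ∎

### 3.4 Analysis of the Overlaps

Let $\ell=\lceil(\log n)^{1/2}\rceil$ and $r=\lceil3(\log n)^{1/3}\rceil$. Call a time $s$ *good* if every path in $H_s$ with at most $\ell$ links contains at most $r$ overlaps. Paths are always simple. The good times form an initial segment of $\{0,\dots,Q\}$.

We first show that the cells overlap only slightly.

**Lemma 8.** *With probability $1-o(1)$, time $Q$ is good.*

*Proof.* A path of $B$ with at most $\ell$ links is described by its first node and a sequence of port numbers. There are $n^{1+o(1)}$ descriptions. Fix one, and expose its links before the algorithm starts, without showing them to the algorithm. Suppose that they form a path $P$.

The run involves at most $2Q$ further random choices of nodes: the centers, and the far ends of queried links outside $P$. Call such a choice an *entry* if it selects a node of $P$. Given $P$ and the past, a center is uniform among $\Omega(n)$ nodes, and a matched port is uniform among at least $N-Q-\ell$ ports. So each choice is an entry with probability $O(\ell/n)$. The probability of at least $r$ entries is therefore at most $O(Q\ell/n)^r\le n^{-3+o(1)}$.

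At any time, the touched nodes of $P$ and the queried links of $P$ form a union of disjoint subpaths. Only an entry can create a new subpath. A tree link on $P$ extends a subpath, and an overlap on $P$ merges two of them. Hence $P$ has no more overlaps than entries. A union bound over the descriptions proves the lemma. ∎

Give a tree link the weight $\omega_e=\gamma\theta$ and an overlap the weight $\omega_e=\Lambda\theta^{-4}$. The weight of a path or cycle is the product of the weights of its links. Let $\Gamma_s(u,v)$ be the total weight of the paths from $u$ to $v$ in $H_s$, where the empty path has weight 1.

The next lemma uses the fact that, in operator norm, paths in a tree grow at the square root of the branching rate. The same phenomenon governs small subgraphs of Ramanujan graphs [14, 15].

**Lemma 9.** *At every good time $s$, we have $\|\Gamma_s\|\le(\log n)^{O(r)}$.*

*Proof.* We use repeatedly that the operator norm is monotone on nonnegative matrices.

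Root every cell at its center. Let $Y(u,v)=1$ if $v$ is the parent of $u$, and $Y(u,v)=0$ otherwise. The columns of $Y^i$ have disjoint supports. So $\|Y^i\|^2$ is the largest number of descendants of a node at depth $i$, which is at most $\Delta^2b^{i/2}$.

Let $D_j$ count the paths made of $j$ tree links. Such a path goes up and then down, so $D_j\le\sum_{i=0}^jY^i(Y^{\mathsf T})^{j-i}$ entrywise. Therefore
$$\|D_j\|\le(j+1)\Delta^2\,b^{j/4}.$$
The adjacency matrix $J$ of the overlaps has norm at most $\Delta$.

Let $\Gamma^{(j)}$ be the part of $\Gamma_s$ due to paths with exactly $j$ links. For $j\le\ell$, such a path has at most $r$ overlaps. Cutting it at the overlaps gives, entrywise,
$$\Gamma^{(j)}\le\sum_{i\le r}\ \sum_{j_0+\dots+j_i=j-i}(\gamma\theta)^{j-i}(\Lambda\theta^{-4})^i\,D_{j_0}JD_{j_1}\cdots JD_{j_i}.$$
The inner sum has at most $(\ell+1)^{i+1}$ terms. Hence $\|\Gamma^{(j)}\|\le(\log n)^{O(r)}\xi^j$.

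Since $r\log\log n=o(\ell)$, we get $\|\Gamma^{(\ell)}\|\le1/2$. Cutting a longer path into blocks of $\ell$ links gives
$$\Gamma_s\le\sum_{i\ge0}\big(\Gamma^{(\ell)}\big)^i\sum_{j<\ell}\Gamma^{(j)},$$
and the lemma follows. ∎

*Proof of Proposition 7.* Let $F\subseteq H$ be even, with node set $V(F)$ and with $z$ overlaps. Its tree links form a forest, so $|F|-|V(F)|\le z$. Summing over the constraints of degree at least 4 in $F$,
$$|F|-2n_2(F)=\sum_{c:\deg_Fc\ge4}\deg_Fc\le2\sum_{v\in V(F)}(\deg_Fv-2)\le4z .$$
Thus $\theta^{2n_2(F)}\lambda^F\le\prod_{e\in F}\omega_e$.

Every even set is a union of link-disjoint cycles, where two parallel links count as a cycle. If $X$ is the total weight of the cycles of $H$, it follows that $W\le\gamma(e^X-1)$.

Let $\tau$ be the last good time. Let $X'$ be the total weight of the cycles whose last queried link $e_s$ has $s-1\le\tau$. By Lemma 8, $X=X'$ with probability $1-o(1)$.

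A cycle completed at time $s$ consists of the overlap $e_s$ and a path in $H_{s-1}$ from $u_s$ to the far end of $e_s$. Given the past and the queried port, this far end equals any given node with probability at most $\Delta/(N-Q)$. The past also determines whether $s-1\le\tau$. So
$$\mathbb E X'\le\frac{\Delta\Lambda\theta^{-4}}{N-Q}\ \mathbb E\sum_{s\le\min(\tau+1,\,Q)}\ \sum_v\Gamma_{s-1}(u_s,v).$$

Let $U$ be the set of touched nodes at the end of the run, so $|U|\le2Q$. A node occurs as $u_s$ at most $\Delta$ times, and $\Gamma_{s-1}\le\Gamma_\tau$ entrywise in the range of the sum. The double sum is therefore at most
$$\Delta\,\mathbf 1_U^{\mathsf T}\Gamma_\tau\mathbf 1_U\le2\Delta Q\,\|\Gamma_\tau\|.$$
By Lemma 9, $\mathbb EX'\le(\log n)^{O(r)}\,Q/n=o(1)$. Markov's inequality completes the proof. ∎

## 4 Approximation on General Graphs

In this section, we turn planted instances into graphs and prove our two lower bounds.

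**Theorem 10.** *Every $0.876$-approximation of the maximum cut of $n$-vertex graphs requires $\Omega(n/2^{(\log n)^{2/3}})$ queries. This holds even for graphs of maximum degree 84.*

**Theorem 11.** *Let $d\ge34$ and $0<c\le1/(6\log d)$. On $c$-tree-like graphs of maximum degree at most $d$, distinguishing*
$$\mathrm{mc}(G)\ge\tfrac12+\tfrac12d^{-1/4}\qquad\text{from}\qquad\mathrm{mc}(G)\le\tfrac12+1.2\,d^{-1/2}$$
*requires $\Omega(n/2^{(\log n)^{2/3}})$ queries.*

By Theorems 1 and 11, the best error achievable on these graphs with $n^{1-\Omega(1)}$ queries is $\frac12d^{-1/4}+O(d^{-1/2})$.

Given an instance from Section 3, define a graph $G$ on the $2n$ vertices $(v,s)$, where $v$ is a variable and $s=\pm1$. Consider a constraint with links $e_1,\dots,e_k$ to variables $v_1,\dots,v_k$. For each $s=\pm1$, put a clique on the vertices
$$(v_1,s\sigma_{e_1}),\ \dots,\ (v_k,s\sigma_{e_k}).$$
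The result is a regular multigraph of degree $d(k-1)$.

For $i=O(\log n)$, the expected number of cycles of length $2i$ in $B$ is at most
$$\frac{(nd(d-1))^i\,(mk(k-1))^i}{(N-2i)^{2i}}=O(b^i). \tag{5}$$
We omit the constraints that lie on cycles of length 2 or 4. This makes $G$ simple, and with probability $1-o(1)$ it changes $\mathrm{mc}(G)$ by $o(1)$. A query to $G$ can be answered with $O(1)$ link queries. So Theorem 4 applies to algorithms that make $\Omega(n/2^{(\log n)^{2/3}})$ queries to $G$, for a small enough implied constant.

We will take $\nu$ with $\mathbb E[y_iy_j]=-\theta$ for all $i\ne j$. In the planted model, put $(v,s)$ on side $sx_v$. The two cliques of a constraint $c$ then receive the sides $y_c$ and $-y_c$. By the law of large numbers, with probability $1-o(1)$,
$$\mathrm{mc}(G)\ge\frac{1+\theta}2-o(1). \tag{6}$$

For the null model, we use a first moment bound. For $t>0$ and uniform independent signs $a_1,\dots,a_j$, let
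$$f_j=\mathbb E\exp\Big(-\frac t2\sum_{i<i'}a_ia_{i'}\Big),\qquad\mu(\alpha)=\sum_{j=0}^k\binom kj\alpha^j(1-\alpha)^{k-j}f_jf_{k-j}.$$
Let $h$ be the binary entropy in nats.

**Lemma 12.** *Let $k\le4$ and $t,\eta>0$, and suppose that*
$$\max_{0\le\alpha\le1}\Big(\ln2+h(\alpha)+\frac dk\ln\mu(\alpha)\Big)<\frac dk\,t\eta. \tag{7}$$
*Then in the null model, with probability $1-o(1)$, we have $\mathrm{mc}(G)\le\frac12+\eta/\binom k2$.*

*Proof.* Omitting constraints only decreases the maximum cut, so we keep them all. Fix a cut. Call a variable *split* if its two vertices are on opposite sides. The other variables have both vertices on side $+1$ or both on side $-1$, so there are three types. At most $e^{n(\ln2+h(\alpha))}$ cuts have exactly $\alpha n$ split variables.

Consider a constraint, and let $a_i$ be the side of $(v_i,\sigma_{e_i})$. Let $g$ be the average number of cut edges in its two cliques. A pair of ports with one split and one unsplit variable is cut in exactly one of the two cliques. Hence
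$$g-\frac12\binom k2=-\frac12\sum a_ia_{i'},$$
where the sum is over the pairs $i<i'$ that are both split or both unsplit.

The types seen at the $N$ constraint ports form a uniform arrangement of a fixed multiset. This is the law of $N$ independent draws with the same frequencies, conditioned on an event of probability at least $(N+1)^{-3}$. We may therefore compute with independent draws and lose a factor $(N+1)^3$.

At split ports, the $a_i$ are uniform and independent. At unsplit ports, they are independent with a common mean $z$. For $j\le4$ such signs, the expectation defining $f_j$ is a polynomial in $z^2$. It is linear for $j\le3$. For $j=4$, it is quadratic with leading coefficient $\frac38e^t-\frac12+\frac18e^{-3t}\ge0$. So it is convex in $z^2$. At $z^2=1$ it is at most $1\le f_j$, so its maximum is attained at $z=0$.

It follows that, summing over the constraints,
$$\mathbb E\exp\Big(t\sum_c\Big(g_c-\frac12\binom k2\Big)\Big)\le(N+1)^3\mu(\alpha)^m .$$
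Markov's inequality, condition (7) and a union bound over all cuts give the lemma. ∎

*Proof of Theorem 10.* Take $k=4$ and $d=28$, so that $G$ has maximum degree 84 and $b=81$. With probability $0.999$, let $\nu$ output a uniform vector with two entries of each sign. Otherwise, let it output a uniform vector of $\{\pm1\}^4$. Then $\theta=0.333$ and $b\theta^4=0.999^4<1$.

By (6), a planted graph has $\mathrm{mc}(G)\ge3.999/6-o(1)$ with probability $1-o(1)$. In Appendix A, we verify (7) for $t=\ln2$ and $\eta=0.503$. So a null graph has $\mathrm{mc}(G)\le3.503/6$ with probability $1-o(1)$.

Since $0.876\cdot3.999>3.503$, a $0.876$-approximation distinguishes the two models. The bound follows from Theorem 4. ∎

*Proof of Theorem 11.* Take $k=2$ and $d^{-1/4}<\theta<(d-1)^{-1/4}$, and let $\nu$ be the symmetric distribution with $\mathbb E[y_1y_2]=-\theta$. Theorem 4 applies, and (6) gives the planted value.

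We have $\mu(\alpha)\le\cosh(t/2)\le e^{t^2/8}$. With $\eta=1.2\,d^{-1/2}$ and $t=4\eta$, condition (7) follows from $\ln4<d\eta^2=1.44$. This gives the null value.

It remains to check that $G$ is $c$-tree-like. Let $j=c\log(2n)$. A cycle of $G$ of length at most $j$ projects to a closed non-backtracking walk in $B$ of length at most $2j$, and this walk contains a cycle. By (5), the expected number of vertices of $G$ on such short cycles is $O(jd^{2j})=O(n^{1/3}\log n)$. So in both models $G$ is $c$-tree-like with probability $1-o(1)$. ∎

## A Proof of Condition (7) for Theorem 10

Let $k=4$, $d=28$, $t=\ln2$ and $\eta=0.503$. Direct enumeration gives
$$f_0=f_1=1,\qquad f_2^2=\frac98,\qquad f_3=\frac{13\sqrt2}{16},\qquad f_4=\frac{81}{64}.$$
With $s=(2\alpha-1)^2\in[0,1]$,
$$\mu(\alpha)=\frac{1+6s+s^2}{8}f_4+\frac{1-s^2}{2}f_3+\frac{3(1-s)^2}{8}f_2^2\le1.15461+0.10547s+0.00556s^2 .$$
The power series of the entropy gives
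$$h(\alpha)\le\ln2-\frac s2-\frac{s^2}{12}-\frac{s^3}{30}-\frac{s^4}{56}.$$
By concavity of the logarithm, $\ln\mu\le\ln1.215+\mu/1.215-1$. Combining these bounds,
$$\ln2+h(\alpha)+7\ln\mu(\alpha)\le2.4016+\psi(s),\qquad\psi(s)=0.1077s-0.0513s^2-\frac{s^3}{30}-\frac{s^4}{56}.$$

The function $\psi$ is concave on $[0,1]$, with $\psi(0.58)<0.0367$ and $0<\psi'(0.58)<0.0007$. It lies below its tangent at $0.58$, so $\psi<0.037$ on $[0,1]$. The left side of (7) is therefore less than $2.439$. The right side is $7\cdot0.503\cdot\ln2>2.440$. ∎
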